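\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Accessibility classes in arbitrary center dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the accessibility classes of a $C^2$ center bunched partially hyperbolic diffeomorphism are injectively immersed $C^1$ submanifolds, in every center dimension and without dynamical coherence. They are $C^r$ if the diffeomorphism is $C^{r+1}$ and $r$-bunched. Wilkinson conjectured this for $C^r$ diffeomorphisms; we show that in that form it is false for every $r\ge1$. Without bunching, every class is locally compact in its intrinsic topology. It is a topological manifold if the center has dimension at most two, or if it has dimension three and the diffeomorphism is dynamically coherent.
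\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $f$ be a partially hyperbolic diffeomorphism of a closed manifold $M$, with splitting
$$TM=E^s\oplus E^c\oplus E^u$$
(definitions are in Section \ref{s.prelim}). The bundles $E^s$ and $E^u$ are tangent to invariant foliations $W^s$ and $W^u$, which are usually not smooth. The \emph{accessibility class} of a point $x$ consists of the points reached from $x$ by concatenating finitely many paths, each inside a leaf of one of these foliations. One calls $f$ \emph{dynamically coherent} if $E^{cs}=E^c\oplus E^s$ and $E^{cu}=E^c\oplus E^u$ are also tangent to invariant foliations.

J. Rodriguez Hertz and V\'asquez \cite{RHV} proved that if $f$ is dynamically coherent and $\dim E^c=2$, then the classes are topologically immersed manifolds, and that they are $C^1$ under a bunching condition. Here we study the classes without either hypothesis. Like a leaf of a foliation, a class has an \emph{intrinsic topology}, which may be finer than the one induced by $M$. Put $E^{su}=E^s\oplus E^u$ and $d=\dim E^{su}$.

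\begin{maintheorem}\label{t.A}
Let $N$ be an accessibility class of a $C^1$ partially hyperbolic diffeomorphism $f$. In its intrinsic topology, $N$ is locally compact, locally connected, metrizable and homogeneous, and the inclusion $N\to M$ is locally an embedding. The mod $2$ cohomological dimension $k$ of $N$ satisfies $d\le k\le\dim M$, and:
\begin{enumerate}
\item if $k=\dim M$, then $N$ is open;
\item if $k=d$, then $N$ is an injectively immersed $C^1$ submanifold tangent to $E^{su}$;
\item if $k=d+1$, or if $k=d+2$ and $f$ is dynamically coherent, then $N$ is a topological $k$-manifold.
\end{enumerate}
In particular, all classes are topological manifolds if $\dim E^c\le2$, and also if $\dim E^c=3$ and $f$ is dynamically coherent.
\end{maintheorem}

Under bunching no restriction on the center remains. This is our main result.

\begin{maintheorem}\label{t.B}
Let $r\ge1$ and $0<\theta\le1$. If $f$ is $C^{r+\theta}$, partially hyperbolic and $(r,\theta)$-bunched in the sense of \eqref{e.bunch}, then every accessibility class is an injectively immersed $C^r$ submanifold.

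In particular, the classes are $C^r$ if $f$ is $C^{r+1}$ and $r$-bunched, and they are $C^1$ if $f$ is $C^2$ and center bunched.
\end{maintheorem}

The case $r=1$ contains both cases of \cite[Theorem B]{RHV}. For general $r$, Theorem \ref{t.B} should be compared with the following.

\begin{conjecture}[Wilkinson {\cite[Conjecture 1.3]{W}}]\label{c.W}
Each accessibility class of an $r$-bunched partially hyperbolic $C^r$ diffeomorphism is an injectively immersed $C^r$ submanifold.
\end{conjecture}

Theorem \ref{t.B} proves this when $f$ has one more derivative, and in particular for all $C^\infty$ diffeomorphisms. Some extra regularity is necessary, however strong the bunching.

\begin{maintheorem}\label{t.C}
For every real $r\ge1$ there is a volume preserving, dynamically coherent, partially hyperbolic $C^r$ diffeomorphism of $\T^4$ which is $(r',\theta)$-bunched for all $r'$ and $\theta$, and none of whose accessibility classes is an injectively immersed $C^r$ submanifold. Thus Conjecture \ref{c.W}, as stated, fails for every $r\ge1$.
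\end{maintheorem}

By Theorem \ref{t.B}, the classes in these examples are $C^{r'}$ whenever $1\le r'<r$.

Accessibility is central to the Pugh--Shub approach to stable ergodicity \cite{PS,BW}, and the structure of the classes is the subject of Problem 16 in \cite{HHU07}. It was understood for one-dimensional center in \cite{HHU08}, and for two-dimensional center in \cite{FRH,HS,RHV}. The recent paper \cite{AU} lists the general case as open. Theorem \ref{t.B} solves the part of Problem 16 that concerns smoothness. We do not solve the rest. Without bunching we do not know whether the classes are manifolds outside the cases of Theorem \ref{t.A}, and we do not address the semicontinuity of their dimension.

Wilkinson \cite{W} treated classes that are graphs of continuous sections over an accessible base. She also suggested that locally compact classes could be handled with the theorem of Repov\v s, Skopenkov and \v S\v cepin \cite{RSS}, which says that locally compact $C^1$-homogeneous sets are submanifolds. Our first step shows that every class is intrinsically locally compact, because a cycle of top dimension cannot be moved off its support. Arguments of this kind go back to work of Montgomery \cite{M} and Gleason and Palais \cite{GP} on topological groups. The second step replaces center holonomies, which need not exist, by finite jets. It is modeled on the fake foliations of \cite{BW} and the central jets of \cite{W}; for the linear part see also Saghin \cite{Sa}. The last step adapts the homogeneity principle of \cite{RSS,W} to these approximate symmetries. It uses a standard tangent cone argument of variational analysis \cite[Chapter 6]{RW}, and a blow-up in the manner of Simon \cite{Si} that takes the place of Journ\'e's theorem.

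\section{Preliminaries}\label{s.prelim}

A diffeomorphism $f$ is \emph{partially hyperbolic} if there are a continuous invariant splitting as above, with $E^s$ and $E^u$ nontrivial, a Riemannian metric, and positive continuous functions with $\nu,\hat\nu<1$ and $\nu<\gamma<\hat\gamma^{-1}<\hat\nu^{-1}$, such that unit vectors $v^*\in E^*_x$ satisfy
$$|Df\,v^s|<\nu(x),\qquad \gamma(x)<|Df\,v^c|<\hat\gamma(x)^{-1},\qquad \hat\nu(x)^{-1}<|Df\,v^u|.$$
We say that $f$ is \emph{$(r,\theta)$-bunched} if these data can be chosen so that
\begin{equation}\label{e.bunch}
\nu<\gamma^r,\quad \hat\nu<\hat\gamma^r,\quad
\nu^\theta<\gamma\min(\hat\gamma,\hat\gamma^r),\quad
\hat\nu^\theta<\hat\gamma\min(\gamma,\gamma^r).
\end{equation}
For $\theta=1$ this is the \emph{$r$-bunching} of \cite{W}, because $\nu<\gamma$ and $\nu<\gamma\hat\gamma^r$ imply $\nu<\gamma\hat\gamma$, and symmetrically. For $r=1$ it reduces to $\max(\nu,\hat\nu)^\theta<\gamma\hat\gamma$. \emph{Center bunching} is the case $r=\theta=1$.

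All inequalities are strict, so we take the metric and the four functions to be smooth. We write $\nu_n(x)=\nu(x)\nu(fx)\cdots\nu(f^{n-1}x)$, and likewise for the other functions. Such a product changes by a bounded factor when $x$ moves in a local stable leaf. The ball of radius $\eps$ about $x$ in the leaf $W^*(x)$ is denoted $W^*_\eps(x)$.

We now define the intrinsic topology. Take finitely many continuous foliation charts for $W^s$, each onto $\R^{\dim M}$, such that the preimages of the open unit cube cover $M$. In each chart, multiply the coordinate vector fields along the leaves by a bump function equal to $1$ on the cube. The resulting flows extend by the identity to continuous flows on $M$. Do the same for $W^u$, and list all these flows in a periodic sequence $\phi^1,\phi^2,\dots$. For $t\in\R^m$ put
$$g_t=\phi^m_{t_m}\circ\dots\circ\phi^1_{t_1}.$$
As $m$ and $t$ vary, these homeomorphisms form a group $G$ whose orbits are the accessibility classes. Products and inverses are obtained by linear operations on the parameters.

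Fix a class $N=Gx_*$. Its \emph{intrinsic topology} is the finest one that makes all the maps $t\mapsto g_tx_*$ continuous, and $N$ will always carry it. As a quotient of a countable disjoint union of Euclidean spaces, $N$ is $\sigma$-compact and locally path connected. It is connected, and the inclusion $N\to M$ is continuous. The product of a quotient map with the identity of $\R^m$ is a quotient map, so $(t,y)\mapsto g_t^{\pm1}y$ is continuous on $\R^m\times N$. Thus $G$ acts transitively on $N$ by homeomorphisms.

Two points of one plaque in one of the cubes differ by a map $g_t$, where $t$ is given by their coordinate differences. Hence there is $\eps_0>0$ such that, for $*=s,u$,
\begin{equation}\label{e.slide}
y_j\to y\text{ in }N,\quad y_j'\in W^*_{\eps_0}(y_j),\quad y_j'\to y'\text{ in }M
\quad\Longrightarrow\quad y_j'\to y'\text{ in }N.
\end{equation}

\section{Proof of Theorem \ref{t.A}}

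We use \v Cech cohomology with coefficients in $\Z/2$; see \cite{Br}. Recall that $H^*(K,L)=H^*_c(K\setminus L)$ for a compact pair. A \emph{piece} is a set $K\setminus L$, where $L\subset K$ are compact subsets of $N$. Pieces are embedded in $M$, so there is a largest integer $k\le\dim M$ such that $H^k_c(Y)\ne0$ for some piece $Y$.

Let $\xi$ be a linear form on $H^k_c(Y)$. Its \emph{support} is the set of $y\in Y$ such that $\xi$ is nonzero on the image of $H^k_c(U)$ for every open neighborhood $U$ of $y$ in $Y$. It is closed in $Y$.

\begin{lemma}\label{l.support}
If $Y$ is a piece and $\xi\ne0$, then the support $\Sigma$ of $\xi$ is nonempty and open in $N$. Moreover $H^k_c(V)\ne0$ for every nonempty open $V\subset\Sigma$.
\end{lemma}

\begin{proof}
Since $H^{k+1}_c$ vanishes on pieces, the Mayer--Vietoris map $H^k_c(U)\oplus H^k_c(U')\to H^k_c(U\cup U')$ is onto for open $U,U'\subset Y$. Also, $H^k_c$ commutes with directed unions of open sets. So $\xi$ vanishes on the image of $H^k_c(Y\setminus\Sigma)$. Therefore $\Sigma\ne\emptyset$, and $\xi$ factors through the surjection $H^k_c(Y)\to H^k_c(\Sigma)$. The induced form, still called $\xi$, is nonzero on the image of $H^k_c(V)$ for every nonempty open $V\subset\Sigma$.

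Let $p=g_{t_0}x_*\in\Sigma$. We must show that $g_tx_*\in\Sigma$ for $t$ near $t_0$. Choose an open neighborhood $V$ of $p$ in $\Sigma$ with compact closure $K\subset\Sigma$, and put $L=K\setminus V$. For $\tau\in[0,1]$ let $h_\tau=g_{t_0}g_{t_0+\tau(t-t_0)}^{-1}$, and consider the compact subsets of $N$
$$X=\bigcup_\tau h_\tau(K),\qquad X'=\bigcup_\tau h_\tau(L).$$
If $t$ is close to $t_0$, then $p\notin X'$.

Suppose that $p\notin h_1(K)$. Then $U=X\setminus(X'\cup h_1(K))$ is open in $X$, and $U\cap K$ is a nonempty open subset of $V$. Take $a\in H^k_c(U\cap K)$ with $\xi(a)\ne0$. Since $H^{k+1}_c(U\setminus K)=0$, the class $a$ extends to $H^k_c(U)$. Let $b$ be the image of this extension in $H^k(X,X')$. The maps $h_0,h_1:(K,L)\to(X,X')$ are homotopic. However, $h_0$ is the inclusion, so $\xi(h_0^*b)=\xi(a)\ne0$, while $h_1^*b=0$ because $h_1(K)$ misses $U$. This is a contradiction. Hence $g_tx_*=h_1^{-1}(p)\in K$.
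\end{proof}

So $N$ has a nonempty open subset $\Sigma$ that is locally compact and embedded in $M$. By homogeneity, $N$ is locally compact and locally embedded. Being $\sigma$-compact, it is metrizable, and $k$ is its cohomological dimension. This proves the first assertion of Theorem \ref{t.A}.

A \emph{sheet} is an open subset $S$ of $N$, contained in a translate $g(\Sigma)$, that is a relatively closed subset of an open coordinate ball $O\subset M$. Every point of $N$ lies in a sheet. On a sheet the two topologies agree. By \eqref{e.slide}, a leafwise path in $O$ that meets $S$ stays in $S$.

Every nonempty open subset of a sheet has $H^k_c\ne0$, and a locally compact subset of $\R^k$ with $H^k_c\ne0$ has interior. Together with homogeneity, this proves item (1) and the following fact:
\begin{equation}\label{e.embed}
\parbox{0.82\textwidth}{if a nonempty open subset of $N$ embeds in $\R^j$, then $j\ge k$; and if $j=k$, then $N$ is a $k$-manifold.}
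\end{equation}

\begin{lemma}\label{l.open}
For every $p\in N$ there are $m$ and $t_0\in\R^m$, with $p=g_{t_0}x_*$, such that every sequence converging to $p$ in $N$ is eventually of the form $g_{t_j}x_*$ with $t_j\to t_0$.
\end{lemma}

\begin{proof}
Consider the countably many compact sets $\{g_tx_*:t\in B\}$, where $B$ is a closed rational ball in some $\R^m$. Their boundaries in $N$ are nowhere dense. By Baire's theorem, some point $p=g_{t_0}x_*$ lies in none of these boundaries. Then $t\mapsto g_tx_*$ maps neighborhoods of $t_0$ onto neighborhoods of $p$. Composing with elements of $G$ gives the statement at every other point.
\end{proof}

Let $S$ be a sheet and $p\in S$. Work in a chart centered at $p$, and let $\pi$ be the linear projection to $E^{su}_p$ along $E^c_p$.

\begin{lemma}\label{l.lift}
There is a continuous map $\Lambda(y,b)\in S$, defined for $(y,b)\in S\times E^{su}_p$ near $(0,0)$, such that $\pi\Lambda(y,b)=b$, $\Lambda(y,\pi y)=y$, and
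$$\Lambda(y,b)=y+(b-\pi y)+o(|b-\pi y|)\qquad\text{as }(y,b)\to(0,0).$$
The same holds, as $j\to\infty$, if $\pi$ is replaced by $C^1$ maps $\pi_j$ such that $\pi_j(y)\to0$ and $D\pi_j(y)\to\pi$ when $y\to0$ and $j\to\infty$.
\end{lemma}

\begin{proof}
Write $c=b-\pi y=c^s+c^u$. Move $y$ along its stable leaf so that its $E^s_p$-coordinate changes by $c^s$. Then move along the unstable leaf so that the $E^u_p$-coordinate changes by $c^u$. The resulting point $T_b(y)\in S$ is continuous in $(y,b)$. Since $E^s$ and $E^u$ are continuous, $T_b(y)=y+c+o(|c|)$, and so $|b-\pi T_b(y)|=o(|c|)$. The iterates $T_b^i(y)$ therefore converge uniformly, at a geometric rate. Their limit $\Lambda(y,b)$ lies in $S$, which is closed in $O$. The proof for $\pi_j$ is the same.
\end{proof}

The map $\Lambda(p,\cdot)$ embeds a $d$-ball in $N$, so $k\ge d$. If $k=d$, this ball is open in $N$ by Lemma \ref{l.support}. Then $N$ is, near $p$, a graph over $E^{su}_p$, and $y=\Lambda(p,\pi y)=\pi y+o(|\pi y|)$ on it. So the graph is tangent to $E^{su}_p$ at $p$. As $p$ is arbitrary and $E^{su}$ is continuous, item (2) follows. The next two propositions prove item (3).

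\begin{proposition}
If $k=d+1$, then $N$ is a manifold.
\end{proposition}

\begin{proof}
Let $S_0$ be a small open neighborhood of $p$ in $S$, and call the sets $C_b=S_0\cap\pi^{-1}(b)$ fibers. Applying $\Lambda(\cdot,b)$ to short paths in $S$ shows that nearby points of a fiber are joined by short paths in that fiber, locally uniformly in $S_0$. By \eqref{e.embed}, $\pi$ is not injective near $p$. Hence some fiber contains an arc.

We claim that if $\alpha:I=[0,1]\to C_b$ is an arc, then $\alpha^\circ=\alpha((0,1))$ is open in $C_b$. Take a continuous $\chi:S\to I$ equal to $0$ near $\alpha(0)$ and to $1$ near $\alpha(1)$. For a small closed ball $Q$ about $b$, define $\lambda(t,b')=\Lambda(\alpha(t),b')$ on $I\times Q$. Put $K=\lambda(I\times Q)$ and $L=\lambda(\partial(I\times Q))$. The map $(\chi,\pi)\circ\lambda$ is a self-map of degree one of the pair $(I\times Q,\partial(I\times Q))$. Let $\xi$ be the form on $H^{d+1}(K,L)$ that evaluates $\lambda^*$ on the fundamental class.

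This form is nonzero on the pullback by $(\chi,\pi)$ of a generator supported arbitrarily near $(\frac12,b)$. So its support $\Sigma_\xi$ meets $K\cap(\chi,\pi)^{-1}(\frac12,b)\subset\alpha^\circ$. Now $\Sigma_\xi$ is open in $N$ and closed in $K\setminus L$, and $(K\setminus L)\cap C_b=\alpha^\circ$ is connected. Hence $\alpha^\circ=\Sigma_\xi\cap C_b$, which proves the claim. It follows that fibers contain no triods, and that a circle in a fiber is open and closed in it.

Fix an arc $\alpha$ in a fiber, a point $q\in\alpha^\circ$, and a small connected open neighborhood $S_1$ of $q$. No fiber $C_{b'}$ contains a circle inside $S_1$. Indeed, such a circle would contain the connected set $\Lambda(S_1\cup\alpha(I),b')$, and hence the point $\Lambda(\alpha(0),b')$, which is outside $S_1$.

Choose $a\ne q$ on $\alpha$ so that the subarc from $a$ to $q$ lies in $S_1$. For $y$ near $q$, the points $\Lambda(a,\pi y)$ and $y$ are joined by a unique arc $A(y)$ in $S_1\cap C_{\pi y}$. If $y'$ is close to $y$, apply $\Lambda(\cdot,\pi y')$ to $A(y)$ and add short paths at both ends. This gives a path close to $A(y)$, and it must contain $A(y')$. By symmetry, $A(y)$ is continuous in $y$ for the Hausdorff metric.

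Two distinct points $y,y'$ near $q$ in one fiber are joined by a short arc that avoids $\Lambda(a,\pi y)$. As there are no triods or circles, one of $A(y)$, $A(y')$ properly contains the other. Let $\mu$ be a Whitney map \cite{Na}, that is, a continuous function of compact sets that is strictly increasing under inclusion. Then $y\mapsto(\pi y,\mu(A(y)))\in\R^{d+1}$ is continuous and injective near $q$, and \eqref{e.embed} applies.
\end{proof}

For the remaining case we use the following recognition theorem \cite{Sl}; compare \cite{Y}. \emph{A nondegenerate Peano continuum $X$ without local cut points is a $2$-manifold, possibly with boundary, if each $z\in X$ has a neighborhood $U$ such that every circle in $U\setminus\{z\}$ separates $X$.}

\begin{proposition}
If $k=d+2$ and $f$ is dynamically coherent, then $N$ is a manifold.
\end{proposition}

\begin{proof}
Slide a small disc of a center leaf along stable leaves and then along unstable leaves. By coherence, this gives product coordinates on an open set of $M$. In them, an open subset of a sheet takes the form $C\times\R^d$, with $C$ connected, locally connected and locally compact. By the K\"unneth formula, Lemma \ref{l.support} holds in $C$ with $2$ in place of $k$, and every nonempty open subset of $C$ has $H^2_c\ne0$.

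First, $C$ has no local cut points. Suppose that a point separates a connected open set $U$ into nonempty open sets $U_1$ and $U_2$. Then $H^2_c(U)=H^2_c(U_1)\oplus H^2_c(U_2)$. A nonzero form that vanishes on the second summand has a support that is nonempty, open and closed in $U$, and disjoint from $U_2$. This is impossible.

Fix $q\in C$ and a compact neighborhood $K\ne C$ of $q$. We claim that $H^1(K)\to H^1(J)$ is zero for every circle $J$ close enough to $q$. By Lemma \ref{l.open}, there is a path $h_\tau$ in $G$ that starts at the identity and moves $q$ a short way to a point $q'\ne q$ of $C$. Applying it to $J$ and projecting to $C$ gives a map $\lambda:J\times I\to K$. Put $L=\lambda(J\times\partial I)$, and fix a continuous $\chi:K\to I$ equal to $0$ near $q$ and to $1$ near $q'$. Let $\iota$ generate $H^1(I,\partial I)$.

If $a\in H^1(K)$ is nonzero on $J$, then $\lambda^*(a\smile\chi^*\iota)\ne0$. So evaluation on the cylinder is a form on $H^2(K,L)$ whose support meets $\chi^{-1}(\frac12)$. This support is open and closed in $C\setminus L$, and lies in $K$. But $C\setminus\{q,q'\}$ is connected, so it contains a continuum that contains both $\chi^{-1}(\frac12)$ and a point outside $K$. This continuum misses $L$ when $J$ is close to $q$, a contradiction. The claim follows. It gives $H^2_c(K\setminus J)\ne0$. The support of a nonzero form on this space is open and closed in $C\setminus J$, so $J$ separates $C$.

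Let $K'\subset K$ be a Peano continuum that is a neighborhood of $q$, so small that the claim applies to all its circles. A double cover of a Peano continuum that is trivial over every circle is trivial. Hence $H^1(K)\to H^1(K')$ is zero. Since $q$ is not a cut point of $K'$, it has a small connected open neighborhood $W$ such that $K'\setminus W$ is connected \cite[Chapter I]{Wh}. The map $H^1_c(W)\to H^1(K')$ is then injective, and it factors through $H^1(K)$. So $H^1_c(W)=0$, and $W$ has only one end.

Thus $X=K'/(K'\setminus W)$ is a Peano continuum without local cut points. Each circle in $W$ separates $C$, hence $W$, and hence $X$, because there is only one end. By the recognition theorem, $X$ is a surface. Now apply \eqref{e.embed}.
\end{proof}

This completes the proof of Theorem \ref{t.A}.

\section{Proof of Theorem \ref{t.B}}

Replacing $(r,\theta)$ by $(r+\eps,\theta-\eps)$, we may assume that $r$ is not an integer and that $\theta<1$. Put $\ell=\lfloor r\rfloor$. A family of polynomial maps is \emph{bounded} if their degrees are at most $\ell$ and their coefficients are bounded. A family of smooth maps is \emph{bounded} if they are defined on balls of a fixed radius, with a uniform bound on the derivatives of each order. Direct sums carry the maximum norm, and so does $T_xM=E^s_x\oplus E^c_x\oplus E^u_x$. The letter $\tau$ denotes uniform constants in $(0,1)$.

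We begin with a finite order version of the pseudo-stable manifold theorem.

\begin{lemma}\label{l.graph}
Let $\Psi_n:\cE_n\oplus\cF_n\to\cE_{n+1}\oplus\cF_{n+1}$, $n\ge0$, be a bounded family of polynomial maps between normed spaces of fixed dimensions, with $\Psi_n(0)=0$ and $D\Psi_n(0)(e,\varphi)=(A_ne,B_ne+D_n\varphi)$. Suppose that
$$\|A_n\|\le\lambda_n,\qquad\|D_n^{-1}\|\max(\lambda_n,\lambda_n^r)\le\tau,$$
where the $\lambda_n$ are bounded away from $0$ and $\infty$. Put $\bar\lambda_m=\lambda_0\cdots\lambda_{m-1}$.

There is a unique bounded family of polynomials $p_n:\cE_n\to\cF_n$, with $p_n(0)=0$, such that $\Psi_n$ maps the graph of $p_n$ into that of $p_{n+1}$ up to terms of degree greater than $\ell$. Given $C_0$, there are $\rho,K>0$ with the following property. If $\xi_n=(e_n,\varphi_n)$, $0\le n\le m$, satisfy $|\xi_n|\le\rho$ and $|\xi_{n+1}-\Psi_n(\xi_n)|\le C_0|\xi_n|^r$, then
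\begin{equation}\label{e.graph}
|\varphi_0-p_0(e_0)|\le K|e_0|^r+\frac{K|\xi_m|}{\max(\bar\lambda_m,\bar\lambda_m^r)}.
\end{equation}
All constants depend only on the bounds in the hypotheses.
\end{lemma}

\begin{proof}
For the homogeneous parts of degree $i$, invariance reads
$$p_n^{(i)}=D_n^{-1}p^{(i)}_{n+1}\circ A_n+R_n^{(i)},$$
where $R_n^{(i)}$ depends only on $\Psi_n$ and on the parts of lower degree. Since $\|D_n^{-1}\|\lambda_n^i\le\tau$ for $1\le i\le\ell$, induction on $i$ gives a unique bounded solution.

Put $\eta_n=\varphi_n-p_n(e_n)$ and $\mu_n=\|D_n^{-1}\|^{-1}$. In the coordinates $(e,\eta)$ the linear part of $\Psi_n$ is diagonal, and $\{\eta=0\}$ is invariant to order $\ell$. So there is $C_1$ such that, for any $\eps>0$ and all small enough $\rho$,
$$|\eta_{n+1}|\ge(\mu_n-\eps)|\eta_n|-C_1|e_n|^r,\qquad
|e_{n+1}|\le(\lambda_n+\eps)|e_n|+\eps|\eta_n|.$$
Choose $\eps$ and $K_1$ with $\mu_n-\eps-C_1/K_1\ge\max(\lambda_n,(\lambda_n+2\eps)^r)$. Then choose $\rho$ so small that also $K_1|\eta_n|^{r-1}\le1$.

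Suppose that $|\eta_n|\ge K_1|e_n|^r$. Then both $|e_n|$ and $|\eta_n|$ are at most $(|\eta_n|/K_1)^{1/r}$. Therefore
$$|\eta_{n+1}|\ge\max(\lambda_n,(\lambda_n+2\eps)^r)|\eta_n|\ge K_1|e_{n+1}|^r.$$
By induction, either $|\eta_0|<K_1|e_0|^r$ or $|\eta_m|\ge\max(\bar\lambda_m,\bar\lambda_m^r)|\eta_0|$. As $\eta_m=O(|\xi_m|)$, this gives \eqref{e.graph}.
\end{proof}

For $x\in M$, let $x_n=f^nx$ and $F_n=\exp_{x_{n+1}}^{-1}\circ f\circ\exp_{x_n}$. Let $T_n$ be the Taylor polynomial of degree $\ell$ of $F_n$ at $0$. Since $\hat\nu<\min(\hat\gamma,\hat\gamma^r)$, Lemma \ref{l.graph} applies to $T_n$ with $\cE_n=E^{cs}_{x_n}$, $\cF_n=E^u_{x_n}$ and $\lambda_n=\hat\gamma(x_n)^{-1}$. It gives a polynomial $p_x:E^{cs}_x\to E^u_x$ without linear part. Let $D^{cs}_x$ be the image of a small part of its graph under $\exp_x$. Define $D^{cu}_x$ in the same way from $f^{-1}$, and put
$$D_x=D^{cs}_x\cap D^{cu}_x.$$
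The discs $D_x$ are our substitute for center leaves. We parametrize them by the center coordinate of $\exp_x^{-1}$. This gives a bounded family of maps $\sigma_x$ from a ball of $E^c_x$ to $D_x$, with $D\sigma_x(0)$ the inclusion.

By the plaque family theorem \cite[Theorem 5.5]{HPS}, there is a continuous family of $C^1$ discs $\cP_x$, tangent to $E^{cs}_x$ at $x$, such that $f$ maps a uniform neighborhood of $x$ in $\cP_x$ into $\cP_{fx}$. Fix a small $\rho_1>0$. For $\delta<\rho_1$, let $m=m(x,\delta)\le\infty$ be the first time at which $\hat\gamma_m(x)^{-1}\delta\ge\rho_1$. Let $y\in\cP_x$ and $y_n=\exp_{x_n}^{-1}f^ny$. If $|y_0|\le\delta$, then
\begin{equation}\label{e.orbit}
|y_n|\le\tau^n\hat\gamma_n(x)^{-1}\delta=O(\rho_1)\qquad(n\le m).
\end{equation}
The last term of \eqref{e.graph} is then $O(\delta^r)$ if $m<\infty$. If $m=\infty$, it tends to zero along the orbit. Hence
\begin{equation}\label{e.plaque}
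y_0^u=p_x(y_0^{cs})+O(|y_0|^r)\qquad(y\in\cP_x).
\end{equation}
Having established this, we remain free to decrease $\rho_1$.

\begin{proposition}\label{p.hol}
There are $\eps_1\in(0,\eps_0/2)$ and a bounded family of smooth maps $h_{x,x'}$ from a ball of $E^c_x$ to $E^c_{x'}$, defined for $x'\in W^s_{\eps_1}(x)$ and fixing $0$, with the following properties.
\begin{enumerate}
\item $H_{x,x'}=Dh_{x,x'}(0)$ is continuous in $(x,x')$, and $H_{x',x}=H_{x,x'}^{-1}$.
\item Let $\delta$ be small, $v=O(\delta)$ and $\dist(y,\sigma_x(v))=O(\delta^r)$. Then an unstable path of length $O(\delta^r)$, followed by a stable path of length less than $2\eps_1$, leads from $y$ to a point $y'$ with
$$\dist\big(y',\sigma_{x'}(h_{x,x'}(v))\big)=O(\delta^r).$$
\end{enumerate}
The estimates are uniform in $x$ and $x'$. The same holds with $s$ and $u$ exchanged.
\end{proposition}

\begin{proof}
By \eqref{e.plaque}, $y$ is within $O(\delta^r)$ of $\cP_x$. After moving it that far along $W^u$, and multiplying $\delta$ by a constant, we may assume that $y\in\cP_x$ and $|y_0|\le\delta$. Let $y'$ be the point near $x'$ where $W^s_{2\eps_1}(y)$ meets $D^{cu}_{x'}$. It tends to $x'$ uniformly as $\delta\to0$.

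In the chart $\exp_{x_n}$, write $d_n$ for $x'_n=f^nx'$ and $d_n+y_n+z_n$ for $f^ny'$. Put $\nu_n=\nu_n(x)$. For $n\le m$, the contraction of stable leaves and \eqref{e.orbit} give
\begin{equation}\label{e.z}
|d_n|+|z_n|=O(\eps_1\tau^n\nu_n).
\end{equation}

\emph{Step 1: an equation for $z_0$.} Let $F_n'=F_n(d_n+\cdot)-d_{n+1}$, and let $T_n'$ be its Taylor polynomial of degree $\ell$. Then $z_{n+1}=F'_n(y_n+z_n)-F_n(y_n)$. Since $f$ is $C^{r+\theta}$, we have $\|F_n'-F_n\|_{C^r}=O(|d_n|^\theta)$. So $T_n'-T_n$ has coefficients $O(|d_n|^\theta)$, and
$$z_{n+1}=T_n'(y_n+z_n)-T_n(y_n)+O\big((|y_n|+|z_n|)^{r-1}|z_n|+|d_n|^\theta|y_n|^r\big).$$
In terms of $\zeta_n=\nu_n^{-\theta}z_n$, this becomes
$$\zeta_{n+1}=\nu_{n+1}^{-\theta}\big[T_n'(y_n+\nu_n^\theta\zeta_n)-T_n(y_n)\big]+O\big((|y_n|+|\zeta_n|)^r\big).$$
The polynomials on the right form a bounded family. Eliminate $y_n^u$ by \eqref{e.plaque}, and drop the terms of degree greater than $\ell$. We find that $\xi_n=(y_n^{cs},\zeta_n)$ satisfies $\xi_{n+1}=\Psi_n(\xi_n)+O(|\xi_n|^r)$, for a bounded family $\Psi_n$ that depends only on $(x,x')$. Its linear part is
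$$(e,\zeta)\mapsto\Big(DF_n(0)e,\ \nu(x_n)^{-\theta}DF_n(d_n)\zeta+\nu_{n+1}^{-\theta}\big(DF_n(d_n)-DF_n(0)\big)e\Big).$$
The last term is $O(\eps_1^\theta|e|)$.

Regard $\zeta_n$ as a tangent vector at $x_n'$, and let $\Pi^s,\Pi^{cu}$ be the projections of the splitting at that point. Take
$$\cE_n=E^{cs}_{x_n}\oplus E^s_{x_n'},\qquad\cF_n=E^{cu}_{x_n'},\qquad\lambda_n=\max(\hat\gamma^{-1},\nu^{1-\theta})(x_n).$$
For small $\eps_1$ we have $\|A_n\|\le\lambda_n$ and $\|D_n^{-1}\|\le(\nu^\theta/\gamma)(x_n)$. The hypothesis of Lemma \ref{l.graph} therefore follows from $\nu^\theta<\gamma\min(\hat\gamma,\hat\gamma^r)$ and $\nu<\gamma$.

By \eqref{e.orbit} and \eqref{e.z}, we have $|\xi_n|\le\rho$ for $n\le m$, provided $\rho_1$ and $\eps_1$ are small. If $m<\infty$, then $\bar\lambda_m\ge\rho_1/\delta$. If $m=\infty$, then $|\xi_n|/\bar\lambda_n\to0$. In both cases \eqref{e.graph} gives
\begin{equation}\label{e.q}
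\Pi^{cu}z_0=q(y_0^{cs},\Pi^sz_0)+O(\delta^r+|\Pi^sz_0|^r),
\end{equation}
where $q=q_{x,x'}$ is a bounded family of polynomials vanishing at $0$.

\emph{Step 2: the map $h_{x,x'}$.} Put $w=y_0+z_0$. The condition $y'\in D^{cu}_{x'}$ reads $\Pi^sw=\kappa(\Pi^{cu}w)$, for a bounded family of smooth maps with $\kappa(0)=0$ and $D\kappa(0)=0$. Since $w$ is small, this and \eqref{e.q} give $w=O(\delta)$. Put $\bar v=\exp_x^{-1}\sigma_x(v)$, so that $y_0=\bar v+O(\delta^r)$. Up to errors $O(\delta^r)$, the vector $w$ solves
\begin{equation}\label{e.system}
\Pi^sw=\kappa(\Pi^{cu}w),\qquad\Pi^{cu}(w-\bar v)=q\big(\bar v^{cs},\Pi^s(w-\bar v)\big).
\end{equation}
The linearization of this system in $w$ at the origin is triangular, with the identity on the diagonal. By the implicit function theorem, its exact solutions form a bounded family of smooth maps $W(v)$, and $w=W(v)+O(\delta^r)$.

Next, $\dist(f^ny',x_n')=O(|y_n|+|z_n|)$, and $\hat\gamma_n(x')$ is comparable to $\hat\gamma_n(x)$. So the argument that gave \eqref{e.plaque}, applied along the orbit of $x'$, shows that $y'$ is within $O(\delta^r)$ of $D^{cs}_{x'}$. Hence it is within $O(\delta^r)$ of $D_{x'}$. Item (2) follows if we define $h_{x,x'}(v)$ as the center coordinate of $\exp_{x'}^{-1}\exp_x(d_0+W(v))$.

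\emph{Step 3: the linear part.} Let $v\in E^c_x$ and $w=DW(0)v$, regarded as a vector at $x'$. Differentiating \eqref{e.system} shows that $\Pi^sw=0$ and that $(v,w-v)$ lies on the graph of $Dq(0)$. The orbit of this vector under the maps $D\Psi_n(0)$ is
$$\big(Df^n_xv,\ \nu_n^{-\theta}(Df^n_{x'}w-Df^n_xv)\big).$$
It stays on the invariant linear graphs, so its norm is $O(\bar\lambda_n|v|)$. Since $\nu(x_n)^\theta\lambda_n\le\tau\gamma(x_n)$, we obtain
\begin{equation}\label{e.lin}
|Df^n_{x'}w-Df^n_xv|=O(\tau^n\gamma_n(x)|v|).
\end{equation}
In particular $w$ has no unstable component. Thus $w\in E^c_{x'}$ and $w=H_{x,x'}v$.

We may measure the difference in \eqref{e.lin} in a fixed Euclidean space containing $M$. This changes it by $O(\nu_n\hat\gamma_n^{-1}|v|)$, which is harmless because $\nu<\gamma\hat\gamma$. At most one vector of $E^c_{x'}$ satisfies \eqref{e.lin}, since $Df^n$ multiplies the length of center vectors at $x'$ by at least $\gamma_n(x')$, which is comparable to $\gamma_n(x)$. This characterization of $H_{x,x'}$ is symmetric in the two points, and it passes to limits because the estimate is uniform. Item (1) follows.
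\end{proof}

From now on $S$ is a sheet, viewed in a fixed smooth chart. Let $p_j\to p$ in $S$. Each point near $p_j$ is uniquely of the form $\sigma_{p_j}(v)+a$ with $a\in E^{su}_p$. Put $\pi_j(\sigma_{p_j}(v)+a)=a$. The maps $\pi_j$ form a bounded family, they satisfy the hypothesis of Lemma \ref{l.lift}, and $\pi_j^{-1}(0)=D_{p_j}$ near $p_j$.

\begin{corollary}\label{c.hom}
Let $p_j\to p$ and $q_j\to p$ in $S$. For large $j$ there is a bounded family of smooth maps $h_j$, defined near $p_j$, such that $h_j(p_j)=q_j$, $Dh_j(p_j)\to\mathrm{Id}$, and
$$\dist(h_j(y),S)\le C|y-p_j|^r\qquad\text{for }y\in S\cap D_{p_j},\ |y-p_j|\le\delta_0.$$
Here $C$ and $\delta_0>0$ do not depend on $j$.
\end{corollary}

\begin{proof}
By Lemma \ref{l.open}, $p_j=g_{t_j}x_*$ and $q_j=g_{t_j'}x_*$, where $t_j$ and $t_j'$ have the same limit. Follow the corresponding flow lines from $p_j$ back to $x_*$, and then on to $q_j$. Subdivide each flow time into a fixed number of equal parts, so that all legs are shorter than $\eps_1/2$. Let $\tilde h_j$ be the composition of the maps of Proposition \ref{p.hol} along these legs. The paths converge to one that goes from $p$ to $x_*$ and returns along the same legs. So $D\tilde h_j(0)\to\mathrm{Id}$, by item (1). Define
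$$h_j(\sigma_{p_j}(v)+a)=\sigma_{q_j}(\tilde h_j(v))+a.$$
Applying item (2) along each leg, we join $y$ to a point $y'\in N$ with $|y'-h_j(y)|\le C|y-p_j|^r$. If $j\to\infty$ and $y\to p$, then repeated use of \eqref{e.slide} shows that $y'\to p$ in $N$. Since $S$ is open in $N$, we have $y'\in S$ when $j$ is large and $|y-p_j|$ is small.
\end{proof}

\begin{proposition}\label{p.C1}
Every sheet $S$ is a $C^1$ submanifold, and its tangent spaces contain $E^{su}$.
\end{proposition}

\begin{proof}
For $p\in S$, let $\widehat T_p$ be the set of limits of $(y_j-p_j)/\delta_j$, where $y_j,p_j\to p$ in $S$ and $\delta_j\to0^+$. Let $T_p\subset\widehat T_p$ be the set of those limits obtained with $p_j=p$. By Lemma \ref{l.lift}, both cones are invariant under translation by $E^{su}_p$. The same lemma, applied to $\pi_j$, shows that their vectors in $E^c_p$ can be obtained with $y_j\in S\cap D_{p_j}$.

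Corollary \ref{c.hom} with $q_j=p$ now gives $\widehat T_p=T_p$. In particular $T_p=-T_p$. The corollary with $p_j=p$ gives $Dh_j(p)(T_p\cap E^c_p)\subset T_{q_j}$. Hence
\begin{equation}\label{e.lsc}
\dist(v,T_q)\to0\quad\text{as }q\to p\text{ in }S,\qquad\text{for every }v\in T_p.
\end{equation}

Let $v\in T_p$, and let $y\in S$ be near $p$. The function $\varphi(t)=\dist(y+tv,S)$ is Lipschitz. If $q\in S$ is a nearest point to $y+tv$, then $\varphi(t+s)\le\varphi(t)+\dist(q+sv,S)$. So $\varphi'(t)\le\dist(v,T_q)$ wherever the derivative exists. By \eqref{e.lsc}, $\dist(y+tv,S)=o(t)$ as $y\to p$ and $t\to0^+$. If $w=\lim(y_j-p)/\delta_j\in T_p$, we apply this to $y_j+\delta_jv$ and get $v+w\in T_p$. Thus $T_p$ is a linear subspace. Limits of vectors in $T_q$, as $q\to p$, belong to $\widehat T_p=T_p$. Together with \eqref{e.lsc}, this shows that $T_q$ depends continuously on $q$.

Let $\Pi$ be the orthogonal projection to $T_p$. Since $\widehat T_p=T_p$, we have $|y-y'|\le2|\Pi(y-y')|$ on the compact set $S\cap\bar B(p,\eps)$, for small $\eps$. Given $a\in T_p$ with $|a-\Pi p|<\eps/4$, minimize $|\Pi y-a|$ on this set. The minimum is attained at a point $q$ of the open ball. It equals zero, because $\Pi T_q=T_p$. So near $p$, the set $S$ is the graph of a Lipschitz map whose tangent cones are continuously varying planes. Such a map is $C^1$.
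\end{proof}

The next proposition, applied for $l=1,\dots,\ell$ in turn, completes the proof of Theorem \ref{t.B}.

\begin{proposition}
Let $1\le l\le\ell$, and suppose that $S$ is $C^1$ and is $C^{l-\eps}$ for every $\eps>0$. Then $S$ is $C^\beta$ for every $\beta\in(l,l+1)$ with $\beta\le r$.
\end{proposition}

\begin{proof}
Locally, $S$ is the graph of a map $\psi$ defined on a neighborhood of a closed ball $\bar U\subset\R^k$ of radius less than $1$. Let $\omega(z,\delta)$ be the distance, in the supremum norm on $B(z,\delta)$, from $\psi$ to the polynomials of degree at most $l$. By Campanato's theorem \cite{Ca}, $\psi$ is $C^\beta$ in $U$ if $\omega(z,\delta)=O(\delta^\beta)$ locally uniformly in $U$. Suppose that this fails.

\emph{Step 1: blowing up.} Let $\mathsf d(z)=\dist(z,\partial U)$, and put
$$M_j=\sup\Big\{\frac{\mathsf d(z)^\beta\,\omega(z,\delta)}{\delta^\beta+\delta^{1/2}/j}:\ z\in U,\ 0<\delta\le\mathsf d(z)\Big\}.$$
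These numbers are finite, because $\omega(z,\delta)=O(\delta)$, and they tend to infinity. Choose $(z_j,\delta_j)$ at which the quotient is at least $M_j/2$, and put $m_j=\omega(z_j,\delta_j)$. Then $\delta_j^\beta=o(m_j)$ and $\mathsf d(z_j)/\delta_j\to\infty$. Moreover,
\begin{equation}\label{e.peak}
\omega(z,t\delta_j)\le2^{\beta+1}\max(t^\beta,t^{1/2})\,m_j
\end{equation}
whenever $|z-z_j|$ and $t\delta_j$ are at most $\mathsf d(z_j)/2$.

Let $P_j$ be a best polynomial approximation on $B(z_j,\delta_j)$, and put
$$u_j(v)=m_j^{-1}(\psi-P_j)(z_j+\delta_jv).$$
We compare best approximations on concentric dyadic balls, using \eqref{e.peak}. For radii $t\ge1$ this gives $|u_j(v)|\le C(1+|v|)^\beta$ on balls that exhaust $\R^k$, because $\beta>l$. For radii $t\le1$ it shows that the $u_j$ are uniformly $\frac12$-H\"older on compact sets. Passing to a subsequence, $u_j\to u$ locally uniformly, and $p_j=(z_j,\psi(z_j))\to p\in S$.

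The limit $u$ is at distance $1$, on the unit ball, from the polynomials of degree at most $l$. We shall show that $u$ is a polynomial. Its growth then forces its degree to be at most $l$, which is a contradiction.

Identify $\R^k$ with $T_p=E^s_p\oplus V\oplus E^u_p$ by projection, where $V=T_p\cap E^c_p$. Put $\Theta_j(z,z')=z'-P_j(z)$. Then
\begin{equation}\label{e.theta}
y_j\in S,\quad(y_j-p_j)/\delta_j\to v\quad\Longrightarrow\quad\Theta_j(y_j)/m_j\to u(v).
\end{equation}

\emph{Step 2: tame sequences.} Call a sequence of smooth maps \emph{tame} if the following holds on the balls of radius $R\delta_j$ about their base points, for each $R$. The first derivatives are bounded, and the derivatives of order at most $l+1$ are $O(\delta_j^{-\eps})$ for every $\eps>0$. Compositions of tame sequences are tame. So are inverses, when the first derivatives converge uniformly to an invertible matrix.

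Compare $P_j$ with the Taylor polynomials of $\psi$ at $z_j$ of degrees $1$ and $l-1$. This shows that $m_j=o(\delta_j)$, that $\Theta_j$ is tame at $p_j$, and that $D\Theta_j$ converges uniformly on $B(p_j,R\delta_j)$ to a linear surjection with kernel $T_p$.

On these balls, a tame map differs from its Taylor polynomial of degree $l$ by $O(\delta_j^{l+1-\eps})$, and hence by $o(m_j)$. Therefore:
\begin{equation}\label{e.tame}
\parbox{0.82\textwidth}{if $\Xi_j$ is tame at $0$ and $\Xi_j(\delta_ja)/m_j$ converges for every $a$, then the limit is a polynomial in $a$ of degree at most $l$.}
\end{equation}

Fix $v\in T_p$, and choose $q_j\in S$ with $(q_j-p_j)/\delta_j\to v$.

\emph{Step 3: stable and unstable directions.} Local stable leaves are uniformly $C^r$ \cite{HPS}, and the one through $q_j$ lies in $S$. Write it as a graph over $E^s_p$, and let $\Gamma_j$ be the Taylor polynomial of degree $l$ of this parametrization at $q_j$. Then $\Gamma_j(\delta_ja)$ is within $O(\delta_j^\beta)$ of $S$. So $\Theta_j(\Gamma_j(\delta_ja))/m_j\to u(v+a)$, by \eqref{e.theta}. By \eqref{e.tame}, $u$ is a polynomial of degree at most $l$ on $v+E^s_p$. The same holds on $v+E^u_p$.

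\emph{Step 4: the center direction.} Let $\Pi_V$ be a linear projection onto $V$ that vanishes on $E^{su}_p$. The maps
$$\chi_j(y)=\big(\Pi_V(y-p_j),\ \pi_j(y),\ \Theta_j(y)\big)$$
are tame at $p_j$, and their derivatives converge to an invertible matrix. Also $\chi_j(p_j)=o(\delta_j)$. Hence the maps $\Gamma_j(w)=\chi_j^{-1}(w,0,0)$, $w\in V$, are tame.

The first two components of $\chi_j$ are $C^1$ coordinates on $S$ near $p$. So, given $w\in V$, there is $y_j\in S\cap D_{p_j}$ with $\Pi_V(y_j-p_j)=\delta_jw$, and $(y_j-p_j)/\delta_j\to w$. By \eqref{e.theta}, $\Theta_j(y_j)=O(m_j)$. Thus $y_j=\Gamma_j(\delta_jw)+O(m_j)$.

Take the maps $h_j$ of Corollary \ref{c.hom}, which do not depend on $w$. There are points $y_j'\in S$ with $y_j'=h_j(y_j)+O(\delta_j^r)$, and they satisfy $(y_j'-p_j)/\delta_j\to v+w$. Put $\Xi_j=\Theta_j\circ h_j-\Theta_j$. This sequence is tame. Since $Dh_j(p_j)\to\mathrm{Id}$, we have $D\Xi_j\to0$ uniformly on $B(p_j,R\delta_j)$. Therefore
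$$\Theta_j(y_j')-\Theta_j(y_j)=\Xi_j(y_j)+O(\delta_j^r)=\Xi_j(\Gamma_j(\delta_jw))+o(m_j).$$
By \eqref{e.theta} and \eqref{e.tame}, the map $w\mapsto u(v+w)-u(w)$ is a polynomial of degree at most $l$ on $V$.

Taking $v\in V$, we see that all finite differences of order $l+2$ of the continuous map $u|_V$ vanish. So $u|_V$ is a polynomial of degree at most $l+1$. Taking $v$ arbitrary, we see that the same holds for $u$ on every translate of $V$. Thus $u$ is a polynomial of bounded degree separately in the variables of $E^s_p$, $V$ and $E^u_p$. By Lagrange interpolation, $u$ is a polynomial.
\end{proof}

\section{Proof of Theorem \ref{t.C}}

The example is a skew product by a $C^r$ coboundary whose transfer function has an iterated logarithmic singularity.

Let $A$ be a hyperbolic automorphism of $\T^2$, and decompose a nonzero integer vector as $m=m^s+m^u$ along its eigenspaces. Both summands project to nonzero points homoclinic to $0$. Choose a smooth function $a\ge0$ on $\T^2$ that vanishes near $0$ and satisfies $a(m^u)>0$. Define
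$$g(x,y)=(Ax,\ y+a(x))\qquad\text{on }\T^2\times\T.$$
Moving from $x$ to $x'$ along a stable leaf of $g$ changes $y$ by $\sum_{n\ge0}(a(A^nx)-a(A^nx'))$. Along an unstable leaf the change is $\sum_{n<0}(a(A^nx')-a(A^nx))$. So going around the parallelogram with vertices $0$, $tm^u$, $tm$, $tm^s$ translates the fiber over $0$ by an amount that is continuous in $t$. It is zero for $t=0$, and for $t=1$ it equals
$$\sum_{n\in\Z}\big(a(A^nm^u)+a(A^nm^s)\big)>0.$$
Hence this fiber lies in one accessibility class, and so $g$ has only one class.

Near the origin, in the coordinates $z=(x,y)\in\R^3$, the map $g$ is linear: $g(z)=(Ax,y)$. Let $\chi$ be a smooth function on $(0,\infty)$ that vanishes for $t\ge1/10$ and satisfies
$$\chi(t)=L(t)\sin L(t),\qquad L(t)=\log\log(1/t),$$
for small $t$. Then $t^j\chi^{(j)}(t)\to0$ as $t\to0$, for every $j\ge1$. Write $y^{[r]}$ for $y^r$ if $r$ is an integer, and for $|y|^r$ otherwise. Put
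$$\Phi(z)=y^{[r]}\chi(|z|),\qquad\Phi(0)=0,\qquad\phi=\Phi\circ g-\Phi.$$
The function $\Phi$ is continuous on $\T^3$, and it is $C^r$ away from $0$.

We claim that $\phi$ is $C^r$ everywhere. Near $0$ we have $\phi=y^{[r]}q$, where $q(z)=\chi(|g(z)|)-\chi(|z|)$. Since $|g(z)|$ is comparable to $|z|$, we get $|z|^jD^jq(z)\to0$ for all $j\ge0$. So $\eps^{-r}\phi(\eps z)\to0$ in the $C^r$ norm on $\{1/2\le|z|\le2\}$ as $\eps\to0$. This proves the claim.

Now define
$$f(z,w)=(g(z),\ w+\phi(z))\qquad\text{on }\T^3\times\T.$$
This is a volume preserving $C^r$ skew product over $A$. Its derivative along the $(y,w)$-fibers is unipotent, and it becomes as close to an isometry as we like when we shrink the metric in the $w$-direction. So $f$ is partially hyperbolic and dynamically coherent, with these fibers as center leaves. It is $(r',\theta)$-bunched for every $r'$ and $\theta$.

The homeomorphism $(z,w)\mapsto(z,w+\Phi(z))$ conjugates $g\times\mathrm{Id}$ to $f$, and it preserves the projection to $\T^2$. It carries pairs of forward asymptotic points to such pairs. For $g\times\mathrm{Id}$, the points forward asymptotic to a given point form exactly its stable leaf. The stable leaves of both maps project bijectively onto those of $A$. Hence the conjugacy matches stable leaves, and likewise unstable leaves. Since $g$ has only one class, the classes of $f$ are the graphs of $\Phi+c$, for $c\in\T$.

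If such a graph were an injectively immersed $C^r$ submanifold, it would be embedded, by invariance of domain. Suppose first that $r>1$. Then $\Phi$ is $C^1$, so it would have to be $C^r$. But $\Phi(0,y)$ is $o(|y|^{r'})$ for every $r'<r$ and is not $O(|y|^r)$, which contradicts Taylor's formula. Suppose now that $r=1$. Then $\Phi(x,0)=0$, while $\Phi(0,y)/y$ takes every real value arbitrarily close to $y=0$. So the tangent cone of the graph over the origin spans $\R^4$, and the graph is not a $C^1$ hypersurface. This proves Theorem \ref{t.C}. \qed

\end{document}
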